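\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\bk}{\Bbbk}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{{\mathbb{G}_{\mathrm{m}}}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\IC}{\mathcal{IC}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\irr}{\mathsf{L}}
\newcommand{\mult}{\mathsf{m}}
\newcommand{\Coh}{\mathsf{Coh}}
\newcommand{\Db}{D^{\mathrm{b}}}
\newcommand{\bb}{{\boldsymbol{\beta}}}
\newcommand{\ol}[1]{\overline{#1}}
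\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\sm}{\smallsetminus}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ch}{ch}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title[Simple perverse-coherent sheaves as direct images]{Simple perverse-coherent sheaves\\ as direct images of vector bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe every simple perverse-coherent sheaf on the nilpotent cone of an arbitrary reductive group in characteristic $0$. For each nilpotent orbit we construct a resolution of its closure, and we show that the simple objects attached to that orbit are derived direct images of explicit vector bundles on it. For orbits of height two, in every type, we then obtain a closed formula for the cohomology sheaves as graded representations. These results extend a calculation of Achar and Hardesty for $PGL_3$. Applications include a formula in Kostka numbers for square-zero matrices, and the cohomology of the corresponding tilting modules for quantum groups.
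\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected reductive group over an algebraically closed field $\bk$, with nilpotent cone $\cN$. Up to grading shift, the simple $(G\times\Gm)$-equivariant perverse-coherent sheaves on $\cN$ are the complexes $\IC(C,V)$, where $C$ is a nilpotent orbit and $V$ is an irreducible representation of the stabilizer in $G$ of a point of $C$. They are defined by successive truncations~\cite{ab}, and the definition says little about their cohomology sheaves. In characteristic $0$, those sheaves compute the cohomology of the small quantum group with coefficients in tilting modules~\cite{b2}. Kazhdan--Lusztig theory determines their alternating sum, but not the individual terms.

The lack of an explicit description of $\IC(C,V)$ was pointed out in~\cite[Remark~11]{b1}. As far as we know, the following are the cases treated so far.
\begin{itemize}
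\item The zero orbit is immediate. For trivial $V$, one obtains the structure sheaf of the normalization of $\ol C$, up to shift~\cite[Remark~11]{b1}.
\item All simple objects are known for $SL_2$~\cite{a2}, and for $PGL_3$ in characteristic other than $2$ and $3$, by the main theorem of Achar and Hardesty~\cite[Theorem~7.5]{ah1}.
\item For a minimal orbit, $\IC(C,V)$ is a truncation of the derived direct image of $V$. Over $\mathbb C$, Xu~\cite{xu} has analyzed this direct image with the Borel--Weil--Bott theorem, in order to decide when the underived one is Cohen--Macaulay.
\end{itemize}
Apart from the case of trivial $V$, these all concern isolated singularities.

In the first part of this paper, we treat all $G$, $C$ and $V$ in characteristic $0$. By iterated weighted blow-ups we construct a resolution $\pi:Y\to\ol C$, where $Y$ is a smooth Deligne--Mumford stack. Its boundary is a normal crossings divisor, made up of one smooth divisor $D_O$ for each orbit $O\subset\ol C\sm C$. Every equivariant vector bundle $V$ on $C$ has a natural extension $q^*V$ to $Y$. Our main result (Theorem~\ref{thm:main}) states that
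\[
\IC(C,V)\cong R\pi_*\Big(q^*V\otimes\cO_Y\Big(\sum_O \tfrac{\dim C-\dim O}{2}\,D_O\Big)\Big)[-\tfrac12\codim C].
\]
Neither the resolution nor the twist depends on $V$, and there is no truncation. Each graded piece of each cohomology sheaf is thus a single cohomology group of a vector bundle on a smooth proper stack (Corollary~\ref{cor:pieces}). For the middle orbit of $PGL_3$, these are the groups on the flag variety that appear in~\cite{ah1}.

In the second part, we evaluate these groups for all orbits of height two (Theorem~\ref{thm:height2}). Such orbits include the minimal orbit in every type and all nonzero square-zero orbits in the classical Lie algebras, so their closures can have arbitrarily many singular strata. Here are some features of the answer.
\begin{itemize}
\item The multiplicity space of an irreducible $G$-module is a sum of terms indexed by Weyl group elements, and each term sits in one explicit bidegree.
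\item For square-zero matrices in $\mathfrak{gl}_N$, the multiplicities are sums of Kostka numbers over arc diagrams, signed by the number of crossings (Corollary~\ref{cor:gl}).
\item For $SO_5$ the list of simple objects is now complete, since the regular orbit contributes only $\cO_\cN$.
\end{itemize}

There are two limitations. In height greater than two we have the geometric formula, but no closed formula for the multiplicities. Also, the geometric formula is false in positive characteristic, where we treat only the minimal orbit (\S\ref{ss:charp}).

Several ideas come from earlier work. The deep input is Bezrukavnikov's purity theorem~\cite{b2}, in the form given to it by Achar and Hardesty~\cite{ah2}. The weight bound that we extract from it is closely related to their orbitwise co-$t$-structure~\cite{ah3}. The existence and uniqueness of extensions with bounded weights is an instance of Halpern-Leistner's window theorem~\cite{hl}; for other constructions of kernels for window functors, see~\cite{bdf}. The replacement of truncation by degree with truncation by weight is modelled on weighted cohomology~\cite{ghm,morel}. In the second part we use Kempf's local cohomology method~\cite{kempf}, which Kato~\cite{kato} and Tchoudjem~\cite{tch} have applied to line bundles on wonderful varieties.

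Section~\ref{sec:prelim} collects the known results that we need. The resolution is constructed in Section~\ref{sec:res}, and the main theorem is proved in Section~\ref{sec:main}. Sections~\ref{sec:conv} and~\ref{sec:calc} deal with orbits of height two. Applications are given in Section~\ref{sec:appl}.

\section{Preliminaries on perverse-coherent sheaves}\label{sec:prelim}

\subsection{Notation and conventions}

Except in \S\ref{ss:charp}, the field $\bk$ has characteristic $0$. Our conventions are those of~\cite{ah1}. The group $\Gm$ acts on $\fg=\operatorname{Lie}G$ by $z\cdot x=z^{-2}x$, and the grading shift is $(M\la n\ra)_j=M_{j+n}$. For a $(G\times\Gm)$-stable open set $U\subset\cN$, put $\sD(U)=\Db\Coh^{G\times\Gm}(U)$. From now on, direct and inverse images are derived. Codimensions of orbits are taken in $\cN$, and $\partial C=\ol C\sm C$. We identify a coherent sheaf on $\cN$ with its graded $G$-module of sections.

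For $x\in C$, choose an $\mathfrak{sl}_2$-triple $(x,h,y)$. Let $\fg=\bigoplus\fg(k)$ be the eigenspace decomposition for $h$, and let $\phi:\Gm\to G$ be the cocharacter given by $h$. The cocharacter
\[
\kappa_x(z)=(\phi(z),z)
\]
of $G\times\Gm$ fixes $x$. Given an irreducible $G^x$-module $V$, we let $\kappa_x$ act trivially on it. This yields a $(G\times\Gm)$-equivariant vector bundle on $C$, again denoted by $V$. We put
\[
K(C,V)=\IC(C,V)[\tfrac12\codim C],
\]
so that $K(C,V)$ restricts to $V$ on $C$.

\subsection{Known results}

Let $\D=R\mathcal{H}om(-,\cO_\cN)$. We will use the following facts.
\begin{enumerate}
\item[(K1)] Let $O\subset\partial C$ be an orbit, and let $m=\frac12(\dim C-\dim O)$. Near $O$, the cohomology sheaves of $K(C,V)$ vanish in degrees $\ge m$, and its local cohomology along $O$ vanishes in degrees $\le m$. See~\cite{ab}.
\item[(K2)] We have $\D K(C,V)\cong K(C,V^*)\la\codim C\ra[-\codim C]$. See~\cite[Lemma~3.1]{ah1}.
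\item[(K3)] For an orbit $i:O\hookrightarrow\cN$, we have $i^!\cO_\cN\cong\cO_O\la\codim O\ra[-\codim O]$. See~\cite[Corollary~2.5]{ah1}.
\end{enumerate}
Let $\sS$ be the set of all objects $K(C,V)\la n\ra[-n]$ with $n\in\Z$.

\begin{thm}[Bezrukavnikov, Achar--Hardesty]\label{thm:silting}
For $A,A'\in\sS$ and $k>0$, we have $\Hom(A,A'[k])=0$.
\end{thm}

Indeed, by~\cite[Theorem~4.5]{ah1}, the members of $\sS$ are the objects $\mathfrak C_\lambda\la n\ra[-n]$, where the $\mathfrak C_\lambda$ are the canonically normalized simple objects. By~\cite{b2}, in characteristic $0$ the $\mathfrak C_\lambda$ are the nonzero direct images of the simple exotic sheaves. The theorem is their silting property~\cite[Theorem~4.8]{ah2}. Equivalently, graded perverse-coherent sheaves form a mixed category~\cite[\S8.2]{ah1}, whose derived category is $\sD(\cN)$ by~\cite{a1}.

The next lemma is a standard property of co-$t$-structures.

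\begin{lem}\label{lem:open}
Theorem~\ref{thm:silting} remains true after restriction to any $(G\times\Gm)$-stable open subset $U\subset\cN$.
\end{lem}
\begin{proof}
The category $\sD(U)$ is the Verdier quotient of $\sD(\cN)$ by the objects supported on $Z=\cN\sm U$. So a morphism $A|_U\to A'[k]|_U$ is given by a roof $A\leftarrow M\to A'[k]$ in which the cone $N$ of $M\to A$ is supported on $Z$.

Perverse-coherent sheaves have finite length, so $N$ is an iterated extension of objects $A''[i]$ with $A''\in\sS$ supported on $Z$. Theorem~\ref{thm:silting} lets us reorder these to obtain a triangle $N_-\to N\to N_+\to$, with $i\le0$ in $N_-$ and $i\ge1$ in $N_+$. As $\Hom(A,N_+)=0$, the map $A\to N$ factors through $N_-$. We may therefore replace $M$ by the cocone of $A\to N_-$. This is an iterated extension of objects $A''[i]$ with $i\le0$, so it has no nonzero map to $A'[k]$.
\end{proof}

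\section{A resolution of an orbit closure}\label{sec:res}

In this section, $H$ is any connected reductive group. We will apply the results both to $G\times\Gm$ and to a Levi subgroup of $G$.

\subsection{Contracting slices}

Let $U$ be an $H$-variety, let $O\subset U$ be a closed orbit, and let $x\in O$. A \emph{contracting slice} at $x$ consists of a cocharacter $\kappa:\Gm\to H^x$ and a $\kappa$-stable affine locally closed subscheme $S\ni x$ such that:
\begin{enumerate}
\item[(S1)] the action map $H\times S\to U$ is smooth, and $S\cap O$ is the reduced point $x$;
\item[(S2)] $\kappa$ has positive weights on the maximal ideal $\fm\subset\bk[S]$ of $x$;
\item[(S3)] $\kappa$ is central in a Levi factor of $H^x$, and has positive weights on the Lie algebra of its unipotent radical.
\end{enumerate}
The basic example has $H=G\times\Gm$ and $U$ open in $\cN$, with $\kappa=\kappa_x$ and $S=(x+\fg^y)\cap\cN$ the Slodowy slice.

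Fix a contracting slice. In this section, ``weight'' means $\kappa$-weight. For $\cF\in\Coh^H(U)$, let $\cF_S$ be the graded $\bk[S]$-module $\Gamma(S,\cF|_S)$. By (S1), the functor $\cF\mapsto\cF_S$ is exact, and a morphism of equivariant sheaves is zero (or invertible) as soon as it is so on $S$ and on $U\sm O$.

\begin{lem}\label{lem:W}
Each $\cF\in\Coh^H(U)$ has unique equivariant subsheaves $W^n\cF$, for $n\in\Z$, that agree with $\cF$ on $U\sm O$ and satisfy $(W^n\cF)_S=(\cF_S)_{\ge n}$. The functors $W^n$ are exact, and $W^n\cF\otimes W^{n'}\cG$ maps into $W^{n+n'}(\cF\otimes\cG)$.
\end{lem}
\begin{proof}
Only existence needs proof, since the rest can be checked on $S$. An equivariant coherent sheaf with support in $O$ has finite length. Its composition factors are irreducible $H^x$-modules, and by (S3) each has a single weight.

Let $0\to E'\to E\to E''\to0$ be an extension of two such simple objects, where $E''$ has larger weight than $E'$. We claim that it splits. The ideal $\fm$ raises weights and kills $E'_S$, so it kills $E_S$. Hence $E$ is an $H^x$-module. Its top weight space is a submodule by (S3), and this gives the splitting.

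Let $I$ be the ideal of $O$, and choose $N$ with $\fm^N\cF_S\subset(\cF_S)_{\ge n}$. By the claim, $\cF/I^N\cF$ has a subobject whose composition factors have weights $\ge n$, such that those of the quotient have weights $<n$. Take $W^n\cF$ to be its preimage in $\cF$.
\end{proof}

\subsection{The weighted blow-up}

Form the Rees modules
\[
\cR(\cF)=\bigoplus_{n\in\Z}W^n\cF\cdot t^{-n}\subset\cF[t,t^{-1}],
\]
with $H$ acting trivially on $t$, and with the $n$th summand in degree $n$. Let $\widetilde B=\Spec_U\cR(\cO_U)$. Over the slice there is an isomorphism
\begin{equation}\label{eqn:rees}
\cF_S\otimes\bk[t]\xrightarrow{\sim}\cR(\cF)_S,\qquad u\otimes t^k\mapsto u\,t^{k-d}\quad\text{for $u$ of weight $d$},
\end{equation}
which is natural and compatible with tensor products. In particular $\widetilde B\times_US=S\times\A^1$, and the projection to $S$ is $(s,t)\mapsto\kappa(t)^{-1}s$.

The \emph{weighted blow-up} $\pi:B\to U$ is the quotient by $\Gm$ of the open subset of $\widetilde B$ on which the positive-degree part of $\cR(\cO_U)$ does not vanish. It is the stack-theoretic $\operatorname{Proj}$ of $\bigoplus_{n\ge0}W^n\cO_U$, so it is a Deligne--Mumford stack, proper over $U$. Let $D\subset B$ be the divisor $t=0$. Then $B\sm D=U\sm O$, and
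\[
B\times_US=[((S\sm x)\times\A^1)/\Gm].
\]

The key point is that $B$ retracts equivariantly onto $U\sm O$.

\begin{lem}\label{lem:q}
There is a morphism $q:[B/H]\to[(U\sm O)/H]$ that is the identity away from $D$, is given by $(s,t)\mapsto s$ on $(S\sm x)\times\A^1$, and satisfies $q^*(\cF|_{U\sm O})\cong\cR(\cF)|_B$. The morphism
\[
(q,t):[B/H]\to[(U\sm O)/H]\times[\A^1/\Gm]
\]
is smooth.
\end{lem}
\begin{proof}
By~\eqref{eqn:rees}, $\cR:\Coh^H(U)\to\Coh^{H\times\Gm}(\widetilde B)$ is an exact symmetric monoidal functor. Tannaka duality~\cite[Theorem~1.1]{hr} says that, for algebraic stacks of finite type over $\bk$ with affine stabilizers, morphisms correspond to right exact symmetric monoidal functors between categories of coherent sheaves. So $\cR$ is the pullback along a morphism $[\widetilde B/(H\times\Gm)]\to[U/H]$.

Where $t\neq0$, this morphism is the projection. On $S\times\A^1$ it is $(s,t)\mapsto s$, by~\eqref{eqn:rees}. It therefore restricts to the required $q$. Smoothness is clear away from $D$. Along $D$ it can be checked on the smooth chart $(S\sm x)\times\A^1$, where it follows from (S1).
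\end{proof}

Let $a\in\Z$. We say that $K\in\Db\Coh^H(U)$ is \emph{$a$-balanced along $O$} if all weights of $H^\bullet(S,K|_S)$ are $\ge-a$, and all weights of the local cohomology $H^\bullet_x(S,K|_S)$ are $<-a$. For $M\in\Db\Coh^H(U\sm O)$, put
\[
J_aM=\pi_*(q^*M\otimes\cO_B(aD))\in\Db\Coh^H(U).
\]

\begin{lem}\label{lem:J}
\begin{enumerate}
\item The object $J_aM$ extends $M$, and $H^i(S,J_aM)=H^i(S\sm x,M)_{\ge-a}$. It is $a$-balanced along $O$.
\item If $K$ is $a$-balanced along $O$, then $K\cong J_a(K|_{U\sm O})$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) By Lemma~\ref{lem:q}, $R\Gamma(S,J_aM)$ is the part of degree $-a$ in $R\Gamma(S\sm x,M)\otimes\bk[t]$, where $t$ has degree $-1$. Restriction to $S\sm x$ sets $t=1$, and so identifies it with $R\Gamma(S\sm x,M)_{\ge-a}$. The local cohomology is then the complementary summand, shifted by $[-1]$.

(2) Represent $K$ by a bounded complex, and apply $W^{-a}$ termwise. Since $W^{-a}K$ is the part of degree $-a$ in $\cR(K)$, there are morphisms
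\[
K\longleftarrow W^{-a}K\longrightarrow J_a(K|_{U\sm O}).
\]
They are isomorphisms on $U\sm O$. On $S$ they become
\[
R\Gamma(S,K)\longleftarrow R\Gamma(S,K)_{\ge-a}\longrightarrow R\Gamma(S\sm x,K)_{\ge-a},
\]
and these are isomorphisms by the two weight conditions.
\end{proof}

\subsection{Iteration}\label{ss:iterate}

Let $U_0$ be an $H$-variety with finitely many orbits, and let $C$ be one of them. List the orbits in $\partial C$ as $O_1,\dots,O_d$, in order of nondecreasing dimension, and put $U_k=U_{k-1}\sm O_k$. Then $O_k$ is closed in $U_{k-1}$, and $C$ is closed in $U_d$. Suppose that each $O_k\subset U_{k-1}$ is given a contracting slice. We obtain correspondences
\[
[U_{k-1}/H]\xleftarrow{\ \pi_k\ }[B_k/H]\xrightarrow{\ q_k\ }[U_k/H],
\]
which we compose:
\[
\cY=[B_1/H]\times_{[U_1/H]}[B_2/H]\times\cdots\times_{[U_{d-1}/H]}[B_d/H]\times_{[U_d/H]}[C/H].
\]
Write $\cY=[Y/H]$, where $Y=U_0\times_{[U_0/H]}\cY$. Let $\pi:Y\to U_0$ and $q:\cY\to[C/H]$ be the two projections, and let $D_k\subset Y$ be the pullback of the exceptional divisor of $B_k$.

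\begin{prop}\label{prop:Y}
The Deligne--Mumford stack $Y$ is smooth, and proper over $U_0$. The divisors $D_k$ are smooth and cross normally, and $\pi$ identifies their complement with $C$.

Let $V$ be an equivariant vector bundle on $C$, and let $a_1,\dots,a_d\in\Z$. Up to isomorphism, there is exactly one object of $\Db\Coh^H(U_0)$ that restricts to $V$ on $U_d$ and is $a_k$-balanced along $O_k$ for each $k$, namely
\[
\pi_*\big(q^*V\otimes\cO_Y(a_1D_1+\dots+a_dD_d)\big).
\]
\end{prop}
\begin{proof}
The map $\pi$ is a composite of base changes of the $\pi_k$ and of $C\hookrightarrow U_d$, so it is proper. By Lemma~\ref{lem:q}, the map $\cY\to[C/H]\times[\A^1/\Gm]^d$ is smooth, and away from the $D_k$ all the correspondences are identities. This proves the first assertions.

By Lemma~\ref{lem:J}, the unique object with the stated properties is $J_{a_1}\cdots J_{a_d}V$. Flat base change along the $q_k$ and the projection formula identify it with the displayed direct image.
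\end{proof}

\section{The simple objects as direct images}\label{sec:main}

We now take $H=G\times\Gm$ and $U_0=\cN$, with Slodowy slices.

\begin{prop}\label{prop:weights}
Let $O\subset\partial C$ be an orbit, let $S$ be the Slodowy slice at $x'\in O$, and put $m=\frac12(\dim C-\dim O)$. For $K=K(C,V)$, all weights of $H^\bullet(S,K)$ are $>-m$, and all weights of $H^\bullet_{x'}(S,K)$ are $<-m$.
\end{prop}
\begin{proof}
We work on $U=\cN\sm\partial O$. Let $j$ be the least weight occurring in $H^\bullet(S,K)$, and let $i$ be the largest degree in which it occurs. Since $W^{j+1}$ is exact, the top cohomology sheaf of $K/W^{j+1}K$ lies in degree $i$. It is supported on $O$ and has weight $j$. Choose a simple quotient $V'\la-j\ra$ of it. We obtain a nonzero morphism
\[
K|_U\to V'\la-j\ra[-i]=\big(K(O,V')\la-j\ra[j]\big)[-i-j]\big|_U.
\]
Lemma~\ref{lem:open} gives $i+j\ge0$, and (K1) gives $i<m$. Hence $j>-m$.

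Let $c=\codim C$ and $c'=\codim O$, so that $c'-c=2m$. By (K3), we have $R\Hom_{\bk[S]}(\bk,\bk[S])\cong\bk\la c'\ra[-c']$. Graded local duality and (K2) then show that $H^i_{x'}(S,K)_j$ is dual to
\[
H^{c'-i}(S,\D K)_{-c'-j}\cong H^{2m-i}(S,K(C,V^*))_{-2m-j}.
\]
By the first part, applied to $V^*$, this vanishes unless $-2m-j>-m$, that is, unless $j<-m$.
\end{proof}

We can now prove our main result.

\begin{thm}\label{thm:main}
Let $G$ be a connected reductive group in characteristic $0$, and let $C$ be a nilpotent orbit. Let $\pi:Y\to\ol C\subset\cN$, $q$ and $D_1,\dots,D_d$ be as in \S\ref{ss:iterate}, and put $m_k=\frac12(\dim C-\dim O_k)$. For every irreducible $G^x$-module $V$, there is an isomorphism
\[
\IC(C,V)\cong\pi_*\Big(q^*V\otimes\cO_Y\Big(\sum_k m_kD_k\Big)\Big)[-\tfrac12\codim C]
\]
in $\Db\Coh^{G\times\Gm}(\cN)$. The same holds if any of the $m_k$ are replaced by $m_k-1$.
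\end{thm}
\begin{proof}
By Proposition~\ref{prop:weights}, $K(C,V)$ is both $m_k$-balanced and $(m_k-1)$-balanced along $O_k$. Now apply Proposition~\ref{prop:Y}.
\end{proof}

If $C\ne\{0\}$, then $O_1=\{0\}$, and $D_1$ is a smooth proper stack of dimension $\dim C-1$.

\begin{cor}\label{cor:pieces}
Let $C\neq\{0\}$. The $G$-module $\cH^i(K(C,V))_j$ is zero if $j\le-\frac12\dim C$, and otherwise it is
\[
H^i\Big(D_1,\;q^*V\otimes\cO_Y\Big(-jD_1+\sum_{k\ge2}m_kD_k\Big)\Big|_{D_1}\Big).
\]
\end{cor}
\begin{proof}
The slice at $0$ is $\cN$, and its weights give the grading. Let $M=K(C,V)|_{\cN\sm0}$. By Lemma~\ref{lem:J}, $\cH^i(K(C,V))$ is the part of $H^i(\cN\sm0,M)$ in degrees $>-m_1$. The same lemma shows that the degree $j$ part of $R\Gamma(\cN\sm0,M)$ is the cone of $J_{-j-1}M\to J_{-j}M$. This cone is computed by the displayed bundle on $D_1$.
\end{proof}

\section{Conventions for orbits of height two}\label{sec:conv}

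In this section and the next, the derived subgroup of $G$ is quasi-simple and $C$ has \emph{height two}. That is, $x\neq0$ and $\fg(k)=0$ for $k>2$.

\subsection{Roots and frames}

Choose a maximal torus $T\supset\phi(\Gm)$, and positive roots for which the cocharacter $\eta=-h$ is dominant. (We write cocharacters additively.) Let $\Phi$, $W$ and $\rho$ have their usual meanings, and let $\irr(\xi)$ be the irreducible $G$-module of highest weight $\xi$. Let $P=LU_P$ be the parabolic subgroup with Lie algebra $\bigoplus_{k\ge0}\fg(k)$. It contains the negative Borel subgroup. We write $\Phi_L$, $\Phi_L^+$ and $\rho_L$ for the root data of $L$. Put
\[
X=\fg(2),\qquad X^\circ=L\cdot x,\qquad\Psi=\{\beta\in\Phi\mid\la\beta,\eta\ra=2\}.
\]
Thus $\Psi$ is the set of weights of $X^*\cong\fg(-2)$. The group $U_P$ acts trivially on $X$, and $G^x=L^x\ltimes U_P$ with $L^x$ reductive. The orbit $X^\circ$ is open and affine. For $u\in X^\circ$, let $u^{-1}\in\fg(-2)$ be the element for which $(u,h,u^{-1})$ is an $\mathfrak{sl}_2$-triple. The map $u\mapsto u^{-1}$ is an equivariant open embedding.

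Each $v\in X$ belongs to a triple $(v,h_v,y_v)$ with $h_v\in\fl=\fg(0)$ and $y_v\in\fg(-2)$, unique up to conjugation by $L^v$. Put
\[
\lambda_v=h_v-h,\qquad X_v=\{u\in X\mid[h_v,u]=0\},\qquad m(v)=\tfrac12(\dim C-\dim Gv).
\]
As $[v,X]=0$, we have $X_v=X\cap\fg^{y_v}$, so $X=[\fl,v]\oplus X_v$. The cocharacter $\lambda_v$ fixes $v$, acts on $X_v$ with weight $-2$, and acts on $\fl$ as $h_v$ does. Hence $(v+X_v,\lambda_v)$ is a contracting slice for the action of $L$ on $X$, after the smaller orbits are removed.

A \emph{frame} is a sequence $\bb=(\beta_1,\dots,\beta_l)$ that enumerates a maximal set of pairwise orthogonal roots in $\Psi$. Choosing root vectors $e_\alpha$, we put
\[
v_i=\sum_{s>i}e_{-\beta_s},\qquad\lambda_i=\sum_{s\le i}\beta_s^\vee\qquad(0\le i\le l).
\]
No sum of two elements of $\Psi$ is a root. So their pairings are nonnegative, and orthogonal ones are strongly orthogonal. We may therefore take $h_{v_i}=-\sum_{s>i}\beta_s^\vee$, and then $X_{v_i}$ is spanned by the $e_{-\beta}$ with $\beta\in\Psi$ orthogonal to $\beta_{i+1},\dots,\beta_l$. By maximality $X_{v_0}=0$, so $v_0\in X^\circ$ and $h_{v_0}=h$. It follows that $\lambda_{v_i}=\lambda_i$ and $\lambda_l=\eta$.

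The space $X$ is an irreducible $L$-module, and is an abelian nilradical in $\fg(-2)\oplus\fl\oplus\fg(2)$. By~\cite{rrs}, there is a frame of long roots for which $v_0,\dots,v_l$ represent all the $L$-orbits in $X$. The $h_{v_i}$ have different lengths, so distinct $L$-orbits in $X$ lie in distinct $G$-orbits.

For a frame $\bb$, let $\Theta_\bb$ be the multiset of roots $\beta-\beta_i\in\Phi_L$, where $1\le i\le l$ and $\beta\in\Psi\sm\{\beta_i\}$ is orthogonal to $\beta_{i+1},\dots,\beta_l$ but not to $\beta_i$. Define
\begin{equation}\label{eqn:f}
f_\bb=\prod_{\alpha\in\Phi_L^+}(1-e^{-\alpha})\prod_{\alpha\in\Theta_\bb}(1-e^{\alpha})^{-1},
\end{equation}
expanded as a power series in the $e^{-\alpha}$ with $\alpha\in\Phi_L^+$.

\begin{lem}\label{lem:roots}
Let $\bb$ be a frame.
\begin{enumerate}
\item If $\alpha\in\Phi$ and $\la\alpha,h_{v_i}\ra>0$, then $\la\alpha,h\ra\ge0$.
\item We have $f_\bb=\pm e^{-\sigma}g$, where $g$ involves only roots orthogonal to $\bb$, and where $\la\sigma,\lambda_i\ra=\la\rho,\lambda_i\ra-m(v_i)$ for all $i$.
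\end{enumerate}
\end{lem}
\begin{proof}
Reflecting a root $\alpha$ in some of the $\beta_s$, we can make all its pairings with the $\beta_s^\vee$ nonnegative. Since $C$ has height two, it follows that
\begin{equation}\label{eqn:two}
\sum_s|\la\alpha,\beta_s^\vee\ra|\le2.
\end{equation}
This implies (1).

Suppose that $\alpha\in\Phi_L$ is not orthogonal to $\bb$. By~\eqref{eqn:two}, it pairs to $1$ with one $\beta_s^\vee$, to $-1$ with one $\beta_{s'}^\vee$, and to $0$ with the others. It lies in $\Theta_\bb$ exactly when $s<s'$, and then it occurs once, as $(\alpha+\beta_{s'})-\beta_{s'}$. So $\Theta_\bb$ contains exactly one of $\pm\alpha$, namely the one that is nonnegative on all the $\lambda_i$. Cancelling the corresponding factors in~\eqref{eqn:f} gives $f_\bb=\pm e^{-\sigma}g$, where $\sigma$ is the sum of the positive roots in $\Theta_\bb$ not orthogonal to $\bb$. Thus
\[
\la\sigma,\lambda_i\ra=\la\rho_L,\lambda_i\ra+\tfrac14\sum_{\alpha\in\Phi_L}|\la\alpha,\lambda_i\ra|.
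\]
On the other hand, an element $v$ of height at most two has $\dim Gv=\frac12\sum_{\alpha\in\Phi}|\la\alpha,h_v\ra|$. By (1), if $\la\alpha,\eta\ra>0$ then $|\la\alpha,h_{v_i}\ra|=\la\alpha,\eta-\lambda_i\ra$. Hence
\[
m(v_i)=\la\rho-\rho_L,\lambda_i\ra-\tfrac14\sum_{\alpha\in\Phi_L}|\la\alpha,\lambda_i\ra|.
\]
Adding the last two displays proves (2).
\end{proof}

\subsection{Reduction to the Levi subgroup}

Regard $V$ as an $L$-equivariant bundle on $X^\circ$. By Proposition~\ref{prop:Y}, it has a unique extension $\cF\in\Db\Coh^L(X)$ that is $(m(v)-1)$-balanced along each nonopen orbit $Lv$.

The group $P\times\Gm$ acts on $X$ through the homomorphism to $L$ given by $(p,z)\mapsto\bar p\,\phi(z)^{-1}$, where $\bar p$ is the image of $p$. This sends $\kappa_v$ to $\lambda_v$. So $\cF$ defines a $(G\times\Gm)$-equivariant complex on $G\times^PX$, and the grading on $R\Gamma(X,\cF)$ is the one given by $\eta$. Let $\psi:G\times^PX\to\ol C$ be the Jacobson--Morozov resolution.

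\begin{prop}\label{prop:levi}
We have $K(C,V)\cong\psi_*\cF$. In particular,
\[
R\Gamma(\cN,K(C,V))\cong R\Ind_P^GR\Gamma(X,\cF).
\]
\end{prop}
\begin{proof}
By Propositions~\ref{prop:Y} and~\ref{prop:weights}, it is enough to show that $\psi_*\cF$ is $(m(v)-1)$-balanced along each $Gv\subset\partial C$. We may take $v$ to be one of the $v_i$. Let $S$ be the Slodowy slice at $v$, and let $R\subset G$ be the centralizer of $(v,h_v,y_v)$.

Since $Gv\cap X=Lv$, the projective variety $F=\psi^{-1}(v)$ is a single $G^v$-orbit, of dimension $\dim G/P+\dim Lv-\dim Gv$. By Lemma~\ref{lem:roots}(1), the unipotent radical of $G^v$ lies in $P$, so $F=R/(R\cap P)$.

By (S1), $\psi^{-1}(S)$ is smooth of pure dimension $\dim C-\dim Gv$. Each of its components meets $F$, because $\kappa_v$ contracts $S$ to $v$ and $\psi$ is proper. The closed subvariety $R\times^{R\cap P}(v+X_v)$ of $\psi^{-1}(S)$ contains $F$, and is smooth of the same dimension. So the two coincide, and
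\[
R\Gamma(S,\psi_*\cF)\cong R\Ind_{R\cap P}^RR\Gamma(v+X_v,\cF).
\]
The same holds with supports in $v$. As $\kappa_v$ commutes with $R$ and lies in $P\times\Gm$, induction preserves its weights. The weight conditions on $\cF$ therefore give those on $\psi_*\cF$.
\end{proof}

\section{Determination of the cohomology sheaves}\label{sec:calc}

\subsection{Fixed points}

Apply \S\ref{ss:iterate} to $X^\circ\subset X$. The coordinate ring of each slice is generated in weight $2$. So each weighted blow-up is the ordinary blow-up, followed by taking the square root of its exceptional divisor.

Let $\ol Y\to X$ be the variety obtained by blowing up $0$ and then the strict transforms of the other nonopen orbit closures, in increasing order. It is smooth, with normal crossings boundary $\partial\ol Y$. The stack of \S\ref{ss:iterate} is obtained from $\ol Y$ by taking square roots of the boundary divisors. The direct image to $\ol Y$ of the bundle in Proposition~\ref{prop:Y} is therefore an equivariant vector bundle $\cE$, and the direct image of $\cE$ to $X$ is $\cF$.

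Let $M_v$ be the fibre of $\ol Y$ over $v\in X$.

\begin{lem}\label{lem:fibre}
Let $v\in X\sm X^\circ$.
\begin{enumerate}
\item The preimage of $v+X_v$ in $\ol Y$ is a line bundle over the smooth projective variety $M_v$. Its zero section is cut out by the boundary divisor attached to $Lv$. There is a map $M_v\to\PP(X_v)$ whose fibre over $[u]$ is identified with $M_{v+u}$.
\item The cocharacter $\lambda_v$ fixes $M_v$ pointwise, and its weights on $\cE|_{M_v}$ lie in $\{1-m(v),\,2-m(v)\}$.
\end{enumerate}
\end{lem}
\begin{proof}
The first blow-up that affects the slice turns it into the tautological line bundle over $\PP(X_v)$. Since $\lambda_v$ acts on $X_v$ by scalars, all later centres are pulled back from $\PP(X_v)$. This proves (1), and shows that $\lambda_v$ fixes $M_v$ and has weight $2$ on its conormal bundle in the line bundle.

The computation in Lemma~\ref{lem:J}(1) applies locally on $M_v$. It shows that the sections of $\cE$ on the line bundle are those sections off the zero section that have weights $\ge1-m(v)$. Reducing modulo a fibre coordinate leaves the two stated weights.
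\end{proof}

Let $M=M_0$, so that $\ol Y$ is a line bundle over $M$. Let $M^\circ=\PP(X^\circ)\subset M$, and let $\partial M=M\sm M^\circ$. For a frame $\bb$, let $T_\bb=\bigcap_i\ker\beta_i\subset T$. This group fixes $v_0$, and we write $V_\bb$ for the $T_\bb$-module given by the fibre of $V$ at $v_0$.

\begin{lem}\label{lem:fixed}
The $T$-fixed points of $M$ are in bijection with frames. Let $p$ correspond to $\bb$.
\begin{enumerate}
\item The components of $\partial M$ through $p$ have conormal weights $\beta_i-\beta_{i+1}$, for $1\le i<l$. The other weights of $T_p^*M$ form the multiset $\Theta_\bb$. The conormal weight of $M$ in $\ol Y$ is $\beta_l$.
\item Every $T$-weight $\omega$ of $\cE_p$ satisfies $\la\omega,\lambda_i\ra+m(v_i)\in\{1,2\}$ for $1\le i\le l$. As a $T_\bb$-module, $\cE_p\cong V_\bb$.
\item The map $[u]\mapsto[u^{-1}]$ extends to a morphism $\iota:M\to\PP(\fg(-2))$, and $\iota(p)=[e_{\beta_1}]$.
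\end{enumerate}
\end{lem}
\begin{proof}
A fixed point lies over a root line $[e_{-\beta_l}]\in\PP(X)$, and so belongs to the fibre $M_{v_{l-1}}$. It then lies over a root line $[e_{-\beta_{l-1}}]\in\PP(X_{v_{l-1}})$, and so on, until the slice is zero. This gives the bijection. It also shows that $p$ is reached from $\sum c_ie_{-\beta_i}$ by letting $c_1/c_2,\dots,c_{l-1}/c_l,c_l$ tend to $0$ in turn. In other words, $p=p_l$, where $p_0=v_0$ and $p_i\in M_{v_i}$ is the limit of $\lambda_i(z)^{-1}p_{i-1}$ as $z\to0$.

(1) By (S1), the map $M_{v_i}\to\PP(X_{v_i})$ is transverse to the affine subspace $e_{-\beta_i}+X_{v_{i-1}}$. The conormal weights of this subspace are the elements $\beta-\beta_i$ in the definition of $\Theta_\bb$. For $i>1$, its preimage is the line bundle over $M_{v_{i-1}}$, whose fibre coordinate $c_{i-1}/c_i$ has weight $\beta_{i-1}-\beta_i$. The claim follows by descending induction on $i$.

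(2) The cocharacter $\lambda_i$ fixes $p_i$ and commutes with the later flows. So its weights on $\cE_p$ and on $\cE_{p_i}$ agree, and Lemma~\ref{lem:fibre}(2) applies. In the same way, $\cE_p\cong\cE_{p_0}$ as $T_\bb$-modules.

(3) We show, one orbit at a time starting from $X^\circ$, that inversion is a nowhere vanishing section of $\fg(-2)\otimes\cO(\partial\ol Y)$. Let $v\notin X^\circ$, and let $u\in X_v$ with $v+u\in X^\circ$. Completing $u$ to a graded triple in the centralizer of $(v,h_v,y_v)$, we find that $(v+u)^{-1}=y_v+y_u$, where $y_u\neq0$ is homogeneous of degree $-1$ in $u$. As a section of the twisted bundle, $y_v$ vanishes on $\partial\ol Y$. So by induction $y_u$ is nowhere vanishing over $(v+X_v)\sm v$. By homogeneity it extends across $M_v$ as a nowhere vanishing section, and hence so does $y_v+y_u$. Finally, the inverse of $\sum c_ie_{-\beta_i}$ is a combination of the $c_i^{-1}e_{\beta_i}$ with fixed nonzero coefficients, which gives $\iota(p)$.
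\end{proof}

\subsection{Multiplicities}

Let $\mu$ be an $L$-dominant weight such that $\mu+\rho$ is regular for $G$. Put
\[
\Psi_\mu=\{\beta\in\Psi\mid\la\mu+\rho,\beta^\vee\ra>0\},\qquad n_\mu=|\Psi\sm\Psi_\mu|,
\]
\[
Z_\mu=\Big\{u\in X^\circ\;\Big|\;u^{-1}\in\bigoplus_{\beta\in\Psi_\mu}\fg_\beta\Big\}.
\]
Then $Z_\mu$ is either empty, or a smooth closed subvariety of $X^\circ$ of codimension $n_\mu$. It is stable under the positive Borel subgroup $B_L^+$ of $L$.

Fix a generic cocharacter $\chi$ of $T$ that has the same sign as $\mu+\rho$ on every root. Call a frame \emph{$\mu$-positive} if
\[
0<\la\beta_1,\chi\ra<\dots<\la\beta_l,\chi\ra.
\]
These frames are in bijection with the maximal orthogonal subsets of $\Psi$ that are contained in $\Psi_\mu$. Define
\begin{equation}\label{eqn:a}
a(V,\mu)=(-1)^{n_\mu}\sum_{\bb\ \mu\text{-positive}}\big[\,\ch V_\bb\cdot f_\bb|_{T_\bb}:\mu|_{T_\bb}\big],
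\end{equation}
where the bracket denotes the coefficient of a character. This makes sense by Lemma~\ref{lem:roots}(2), since weights orthogonal to $\bb$ restrict injectively to $T_\bb$.

For an $(\fl,B_L^+)$-module $N$, let $\mult_\mu N$ be the space of $B_L^+$-eigenvectors of weight $\mu$. Such a module is a union of objects of category $\cO$, in which the Verma module of highest weight $\mu$ is projective. So $\mult_\mu$ is exact. For a simple highest weight module $N$, the coefficient of $e^\mu$ in
\begin{equation}\label{eqn:coef}
\ch N\cdot\prod_{\alpha\in\Phi_L^+}(1-e^{-\alpha})
\end{equation}
is $\dim\mult_\mu N$, because $\mu$ is maximal in its dot orbit. The same therefore holds whenever the weight spaces of $N$ for $\chi$ are finite-dimensional and its $\chi$-weights are bounded above. Recall that the cohomology of an equivariant bundle with supports in a $B_L^+$-stable locally closed set is an $(\fl,B_L^+)$-module~\cite{kempf}.

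\begin{prop}\label{prop:calc}
For all $i$, we have $\mult_\mu H^i(X,\cF)\cong\mult_\mu H^i_{Z_\mu}(X^\circ,V)$. This space vanishes for $i\ne n_\mu$, and has dimension $a(V,\mu)$ for $i=n_\mu$.
\end{prop}
\begin{proof}
The right-hand side vanishes for $i\neq n_\mu$, because $X^\circ$ is affine and $Z_\mu$ is smooth. It remains to prove the isomorphism and to compute the Euler characteristic.

\emph{Step 1: cells.} For a frame $\bb$ with fixed point $p$, let $\cC_\bb\subset M$ be the Bia\l ynicki-Birula cell of points that $\chi(z)$ takes to $p$ as $z\to0$. The cells are $B_L^+$-stable affine spaces, and $M$ has a filtration by closed subsets whose successive differences are cells~\cite{bb}. Let $\ol Z=\iota^{-1}\PP(\bigoplus_{\beta\in\Psi_\mu}\fg_\beta)$, so that $\ol Z\cap M^\circ=\PP(Z_\mu)$.

By Lemma~\ref{lem:fixed}(3), $\ol Z$ is the union of the cells with $\la\beta_1,\chi\ra>0$. By Lemma~\ref{lem:fixed}(1), $\cC_\bb$ meets $M^\circ$ exactly when $\la\beta_i,\chi\ra$ increases with $i$. So the cells that meet $\PP(Z_\mu)$ are those of the $\mu$-positive frames.

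If $\la\mu+\rho,\eta\ra\le0$, there are no such frames, so $Z_\mu$ is empty. Also $\mult_\mu H^\bullet(X,\cF)=0$, since $\cF$ is balanced at $0$ and $m(0)=\la\rho,\eta\ra$. So we assume from now on that $\la\mu+\rho,\eta\ra>0$. Let $j=\la\mu,\eta\ra$, and let $\cE_j$ be the degree $j$ part of the direct image of $\cE$ along $\ol Y\to M$. Then $H^i(X,\cF)_j=H^i(M,\cE_j)$.

\emph{Step 2: the contribution of a cell.} The groups $H^i_{\cC_\bb}(M,\cE_j)$ vanish unless $i$ is the codimension $c$ of the cell. Filter $H^c_{\cC_\bb}(M,\cE_j)$ by order of pole. This shows that its character is $(-1)^c\ch(\cE_j)_p\prod_\tau(1-e^\tau)^{-1}$, where $\tau$ runs over the weights of $T_p^*M$, and each factor is expanded in powers that are negative on $\chi$.

Put $\beta_{l+1}=0$. By~\eqref{eqn:coef} and Lemma~\ref{lem:fixed}(1), $(-1)^c\dim\mult_\mu H^c_{\cC_\bb}(M,\cE_j)$ is the coefficient of $e^\mu$ in
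\begin{equation}\label{eqn:cell}
\pm\ch\cE_p\cdot f_\bb\cdot\sum_{n_1,\dots,n_l}e^{\sum_in_i(\beta_i-\beta_{i+1})}.
\end{equation}
Here $n_l\ge0$. For $i<l$, we sum over $n_i\ge0$ if $\la\beta_i,\chi\ra<\la\beta_{i+1},\chi\ra$, and over $n_i<0$ otherwise. The sign is $+$ if the second case does not occur.

Let $s_i=\la\mu+\rho,\lambda_i\ra$. Suppose that some term of~\eqref{eqn:cell}, with arbitrary integers $n_i$, has exponent $\mu$. Pair this exponent with $\lambda_i$, and use Lemmas~\ref{lem:roots}(2) and~\ref{lem:fixed}(2). We find that $s_i-2n_i\in\{1,2\}$, and hence
\begin{equation}\label{eqn:sign}
n_i\ge0\iff s_i>0.
\end{equation}

\emph{Step 3: only $\mu$-positive frames contribute.} The argument is a form of Langlands' combinatorial lemma. Suppose that $\mult_\mu H^c_{\cC_\bb}(M,\cE_j)\ne0$, and write $b_i=\la\beta_i,\chi\ra$. By~\eqref{eqn:sign}, for $1\le i<l$ we have $s_i>0$ if and only if $b_i<b_{i+1}$. Moreover $s_0=0$ and $s_l>0$, and $s_i-s_{i-1}=\la\mu+\rho,\beta_i^\vee\ra$ has the same sign as $b_i$.

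Suppose that $s_i\le0$ for some $i\ge1$, and take $i$ maximal. Then $b_{i+1}>0$ and $b_i>b_{i+1}$. So $b_i>0$, and therefore $s_{i-1}<0$. If $i>1$, this gives $b_{i-1}>b_i>0$ and $s_{i-2}<0$. Continuing, we reach $s_0<0$, a contradiction. So $s_1,\dots,s_l$ are all positive, and $\bb$ is $\mu$-positive.

\emph{Step 4: removing the boundary.} Let $\bb$ be $\mu$-positive. Its cell is transverse to the components of $\partial M$ that it meets. So $H^c_{\cC_\bb\cap M^\circ}(M^\circ,\cE_j)$ is the increasing union of the groups $H^c_{\cC_\bb}(M,\cE_j(N\partial M))$, for $N\ge0$. Allowing these poles adds to~\eqref{eqn:cell} only terms in which some $n_i$ is negative. All the $s_i$ are positive, so by~\eqref{eqn:sign} these terms do not involve $e^\mu$. Thus restriction to $M^\circ$ is an isomorphism after applying $\mult_\mu$.

Now consider the natural maps
\[
\mult_\mu H^i(M,\cE_j)\longleftarrow\mult_\mu H^i_{\ol Z}(M,\cE_j)\longrightarrow\mult_\mu H^i_{\ol Z\cap M^\circ}(M^\circ,\cE_j)=\mult_\mu H^i_{Z_\mu}(X^\circ,V).
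\]
By Steps~1 and~3 and the previous paragraph, the corresponding maps for each single cell are isomorphisms. The filtration by cells and the exactness of $\mult_\mu$ then show that both maps are isomorphisms.

Finally, the Euler characteristic is the sum, over $\mu$-positive frames, of the coefficients of $e^\mu$ in~\eqref{eqn:cell}. By~\eqref{eqn:sign}, we may let all the $n_i$ run over $\Z$. This amounts to restricting characters to $T_\bb$. By Lemma~\ref{lem:fixed}(2), the result is the sum in~\eqref{eqn:a}.
\end{proof}

Let $W^P\subset W$ be the set of $w$ such that $w\rho$ is $L$-dominant, and write $w\bullet\xi=w(\xi+\rho)-\rho$. Our second main result is the following.

\begin{thm}\label{thm:height2}
Let $C$ have height two, let $V$ be an irreducible $G^x$-module, and let $\xi$ be a dominant weight. The multiplicity of $\irr(\xi)$ in $\cH^{i+\frac12\codim C}(\IC(C,V))_j$ is
\[
\sum_w a(V,w\bullet\xi),
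\]
where $a$ is given by~\eqref{eqn:a}, and $w$ runs over the elements of $W^P$ with
\[
\la\rho-w\rho,\eta\ra=i\qquad\text{and}\qquad\la w\bullet\xi,\eta\ra=j.
\]
Each summand is nonnegative, being the dimension of $\mult_\mu H^{n_\mu}_{Z_\mu}(X^\circ,V)$ for $\mu=w\bullet\xi$.
\end{thm}
\begin{proof}
We use Proposition~\ref{prop:levi}. As a complex of $L$-modules, $R\Gamma(X,\cF)$ is the direct sum of its shifted cohomology groups. By the Borel--Weil--Bott theorem, the irreducible $L$-module of highest weight $\mu$ contributes to the multiplicity of $\irr(\xi)$ only if $\mu=w\bullet\xi$ with $w\in W^P$. In that case it induces to $\irr(\xi)[-\ell(w)]$.

By Proposition~\ref{prop:calc}, this $L$-module occurs $a(V,\mu)$ times, in cohomological degree $n_\mu$ and in grading degree $\la\mu,\eta\ra$. Now $\rho-w\rho$ is the sum of the $\ell(w)$ positive roots that are negative on $\mu+\rho$. Of these, $n_\mu$ pair with $\eta$ to give $2$, and the rest give $1$. Hence $\ell(w)+n_\mu=\la\rho-w\rho,\eta\ra$.
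\end{proof}

\section{Applications and consequences}\label{sec:appl}

\subsection{Square-zero matrices}

Let $G=GL_N$, and let $C$ have Jordan type $[2^k,1^{N-2k}]$ with $k\ge1$. Then $L^x=GL_k\times GL_{N-2k}$, so $V=V_\gamma\boxtimes V_\delta$ for dominant weights $\gamma$ and $\delta$. Write $K_{\gamma,\nu}$ for the dimension of the $\nu$-weight space of $V_\gamma$, a Kostka number.

Given a dominant weight $\xi$, put $b_s=\xi_s+\frac{N+1}2-s$. Call a pair $(I,J)$ of disjoint $k$-element subsets of $\{1,\dots,N\}$ \emph{admissible} if the remaining $b_s$, in decreasing order, are the numbers $\delta_t+\frac{N-2k+1}2-t$. A \emph{matching} is a bijection $\tau:I\to J$ with $s<\tau(s)$ for all $s$. Let $\operatorname{cr}(\tau)$ be the number of pairs $s,s'\in I$ with $s<s'<\tau(s)<\tau(s')$.

\begin{cor}\label{cor:gl}
The multiplicity of $\irr(\xi)$ in $\cH^i(K(C,V))_j$ is
\[
\sum_{(I,J)}\ \sum_{\tau}(-1)^{\operatorname{cr}(\tau)}K_{\gamma,(b_s+b_{\tau(s)})_{s\in I}}.
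\]
Here $\tau$ runs over matchings, and $(I,J)$ runs over the admissible pairs with
\[
i=k(N-k)+\sum_{s\in I}s-\sum_{t\in J}t,\qquad j=\sum_{s\in I}b_s-\sum_{t\in J}b_t-k(N-k).
\]
\end{cor}
\begin{proof}
We have $\eta=(1^k,0^{N-2k},(-1)^k)$. An element of $W^P$ is a pair $(I,J)$, recording which $b_s$ form the first and last blocks of $\mu+\rho$. This gives the formulas for $i$ and $j$. The $\mu$-positive frames are the matchings, which we picture as diagrams of arcs.

The roots of $L$ orthogonal to a frame are those of $GL_{N-2k}$, and none of them lies in $\Theta_\bb$. So the factor $g$ in Lemma~\ref{lem:roots} is the Weyl denominator of $GL_{N-2k}$, which imposes admissibility. Two arcs $\beta_s,\beta_{s'}$ with $s<s'$ contribute two roots to $\Theta_\bb$, with sum $\beta_s-\beta_{s'}$. Hence $\sigma$ and $\rho$ agree on the maximal torus of $GL_k$ in $T_\bb$, and the weight of $V_\gamma$ that is selected is $(b_s+b_{\tau(s)})_{s\in I}$.

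Neither of the two roots is positive if the arcs are nested, and exactly one is positive otherwise. So the sign in $f_\bb$ counts the pairs of arcs that are crossing or disjoint. The number of disjoint pairs is $|\{(s,t)\in I\times J\mid s>t\}|=n_\mu$, which leaves $(-1)^{\operatorname{cr}(\tau)}$.
\end{proof}

\begin{rmk}
For the orbit $[2,2]$ in $\mathfrak{gl}_4$, only $I=\{1,2\}$ and $I=\{1,3\}$ admit matchings. So $K(C,V_\gamma)$ has cohomology only in degrees $0$ and $2$. The sheaf $\cH^2$ contains one copy of $\irr(\xi)$ for each dominant $\xi$ with $\sum\xi_s=\gamma_1+\gamma_2$ and $\xi_1+\xi_2\le\gamma_1-2$, placed in degree $\xi_1-\xi_2+\xi_3-\xi_4-2$. In particular, $\IC(C,V_\gamma)$ is concentrated in one degree when $\gamma_1-\gamma_2\le3$.
\end{rmk}

\subsection{Tilting modules for quantum groups}

Let $G$ be simple of adjoint type over $\mathbb C$. Let $\zeta$ be a root of unity whose order is odd, greater than the Coxeter number, and prime to $3$ in type $G_2$. Let $\mathsf u_\zeta$ be the small quantum group. By~\cite{b2} (see also~\cite[\S8.1]{ah1}), each indecomposable tilting module $\mathsf T$ for Lusztig's quantum group with $H^\bullet(\mathsf u_\zeta,\mathsf T)\ne0$ corresponds to a pair $(C,V)$, and
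\[
H^k(\mathsf u_\zeta,\mathsf T)\cong\bigoplus_{i+j=k}\cH^i(K(C,V))_j.
\]
Here we have used the normalization of~\cite[Theorem~4.5]{ah1}. For $C\neq\{0\}$, Corollary~\ref{cor:pieces} thus expresses all these groups as cohomology of vector bundles on $D_1$. In height two, Theorem~\ref{thm:height2} gives the following.

\begin{cor}
If $C$ has height two, then the multiplicity of $\irr(\xi)$ in $H^k(\mathsf u_\zeta,\mathsf T)$ is the sum of the numbers $a(V,w\bullet\xi)$ over all $w\in W^P$ with $\la w\xi,\eta\ra=k$.
\end{cor}
\begin{proof}
We have $\la\rho-w\rho,\eta\ra+\la w\bullet\xi,\eta\ra=\la w\xi,\eta\ra$.
\end{proof}

\subsection{Positive characteristic}\label{ss:charp}

Theorem~\ref{thm:main} fails in characteristic $p>3$, already for $PGL_3$. By~\cite[\S8.2]{ah1}, the module $H^1(-p,p,0)$ is nonzero, and occurs in degree $-p$ in a simple object attached to the middle orbit. The direct image in Theorem~\ref{thm:main} has nothing in degrees below $-2$.

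For completeness, we record the elementary statement that does hold for minimal orbits. Assume that $G$ and $\bk$ satisfy the hypotheses (H1)--(H3) of~\cite{ah1}, that the derived subgroup of $G$ is quasi-simple, and that $C$ is the minimal orbit. Let $x$ span the lowest root space, and let $P$ be the stabilizer of the line $\bk x$, with Levi factor $L$. Write $\Ind_{L^x}^LV=\bigoplus_jV_j$, graded by the highest-root coroot $\eta$.

\begin{prop}
We have $\cH^i(K(C,V))_j\cong R^i\Ind_P^GV_j$ for $i<\frac12\dim C$, and $\cH^i(K(C,V))=0$ for all larger $i$.
\end{prop}
\begin{proof}
Property (K1) holds in any characteristic, and $\partial C=\{0\}$. So $\cH^i(K(C,V))$ is $H^i(C,V)$ for $i<\frac12\dim C$, and is zero otherwise. The map $C\to G/P$ is affine with fibre $L/L^x$, so $H^i(C,V)_j\cong R^i\Ind_P^GV_j$.
\end{proof}

For $PGL_3$, this recovers the tables of~\cite[Theorem~7.5]{ah1}.

\end{document}
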